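# $\mathbf R$-covered foliations are the recurrent ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a taut foliation of a closed 3-manifold is $\mathbf R$-covered if and only if Brownian motion in the universal cover keeps returning to its leaves. In a hyperbolic 3-manifold, we show that the conical limit set of any one leaf determines whether the foliation is $\mathbf R$-covered, has one-sided branching, or has two-sided branching. This proves the conical form of Fenley's conjecture on limit sets of leaves, for all taut foliations.

## §0. Introduction

Let $\mathcal F$ be a taut foliation of a closed 3-manifold $M$, and let $\widetilde{\mathcal F}$ be its lift to the universal cover $\widetilde M$. The space of leaves of $\widetilde{\mathcal F}$ is a simply connected 1-manifold. It may be the line, and then $\mathcal F$ is *$\mathbf R$-covered*. Otherwise it branches, in one transverse direction or in both. Brittenham [Br] showed that some tautly foliated manifolds cannot avoid branching. One would like to know what branching means for the geometry of the leaves.

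For a compact leaf in a hyperbolic manifold the answer is classical. The leaf is either a virtual fiber, with limit set the whole sphere, or quasi-Fuchsian. For general leaves only part of this picture is known. The limit sets are the whole sphere if $\mathcal F$ is $\mathbf R$-covered [Fe1] or has one-sided branching [Fe2],[Ca2]. Fenley's conjecture is that two-sided branching always makes them smaller (see [Fe2], [Ca1] and [Ca3, Question 10.1]). This is known when there is a compact leaf, and in a number of cases governed by a quasigeodesic flow [Fe3],[Fe4]. Even if it holds in general, limit sets cannot single out the $\mathbf R$-covered foliations.

We show here that *conical* limit sets detect all three kinds of behavior. For every taut foliation of a closed hyperbolic 3-manifold, and every leaf of its lift, the conical limit set has

- full measure, if $\mathcal F$ is $\mathbf R$-covered;
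- measure zero and Hausdorff dimension 2, if $\mathcal F$ has one-sided branching;
- Hausdorff dimension less than 2, if $\mathcal F$ has two-sided branching.

This is Theorem 11. No transverse flow, transverse smoothness or minimality is assumed. Behind it is a fact that holds in every closed 3-manifold: a taut foliation is $\mathbf R$-covered exactly when its lifted leaves are recurrent for Brownian motion (Theorem 6). We do not settle Fenley's conjecture for the full limit set. In §6 we say what is missing.

Several of our arguments have precedents. Recurrence in §2 is the Brownian counterpart of a theorem of Deroin, Kleptsyn, Navas and Parwani on symmetric random walks on the line [DKNP]. We prove it by double ergodicity (compare [Ka]). For fibrations it goes back to Rees [Re]. The estimate in §4 is of the kind known for random walks on groups acting on hyperbolic spaces [MT],[Go]. As we recall it, following a random path into the branching was suggested as a heuristic by Calegari [Ca1]. The Cantor set in §5 is built in the manner of Bishop and Jones [BJ], and it is steered by the pairing of $g$ with $g^{-1}$ used in [DKNP]. We know of no precedent for §3, where we show that branching in a single direction already destroys recurrence.

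## §1. Tautness compares any two leaves

Throughout, $M$ is closed and connected, $\Gamma=\pi_1(M)$, and $\mathcal F$ is taut. Our statements concern only $\widetilde M$, so we pass to a finite cover and assume that $M$ and $\mathcal F$ are oriented and transversely oriented. From now on "leaf" means a leaf of $\widetilde{\mathcal F}$, and $\lambda(x)$ is the leaf through $x$.

We use the following standard consequences of Novikov's theorem ([No]; see [Ca4]). Each leaf $\lambda$ is closed, and its complement has two components, $\lambda^-$ and $\lambda^+$. A positively transverse arc meets $\lambda$ at most once, passing from $\lambda^-$ to $\lambda^+$. Write $\lambda<\mu$ if such an arc runs from $\lambda$ to $\mu$. This is a $\Gamma$-invariant partial order, it is an open condition on the pair of leaves, and it implies
$$\lambda\cup\lambda^-\subset\mu^-,\qquad \mu\cup\mu^+\subset\lambda^+ .$$
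Since $\widetilde M$ is connected, any two leaves are joined by a finite chain in which consecutive leaves are comparable.

We say that $\mathcal F$ *branches downward* if two incomparable leaves have a common upper bound, and *upward* if two incomparable leaves have a common lower bound. These agree with the usual definitions by non-separated leaves. The foliation is $\mathbf R$-covered if neither happens. It has *one-sided* or *two-sided branching* if exactly one or both happen. Reversing the transverse orientation exchanges the two directions, so each statement below has a mirror image, which we use freely.

Fix a Riemannian metric on $M$, and lift it to $\widetilde M$.

**Lemma 1.** *There is a constant $C_0$ such that, for all $x,y\in\widetilde M$, there are $g,h\in\Gamma$ with*
$$g\lambda(y)<\lambda(x)<h\lambda(y),\qquad d(x,gy)\le C_0,\qquad d(x,hy)\le C_0 .$$

*Proof:* Call two leaves of $\mathcal F$ equivalent if each can be reached from the other by a positively transverse arc. By tautness this is an equivalence relation with open classes, so there is only one class. Lifting an arc, we find for each pair $(x,y)$ some $g$ with $g\lambda(y)<\lambda(x)$.

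The pairs for which such a $g$ can be chosen with $d(x,gy)<n$ form an open, $\Gamma\times\Gamma$-invariant set. These sets increase with $n$ and $M\times M$ is compact, so one of them is everything. To find $h$, exchange $x$ and $y$ and take the inverse. ∎

**Lemma 2.** *If $\alpha$ and $\beta$ are incomparable and have a common upper bound $\gamma$, then $\beta\subset\alpha^+$ and $\alpha^-\cap\beta^-=\emptyset$. If $\mathcal F$ branches downward, then for every $k$ there are leaves $\alpha_1,\dots,\alpha_k$, all below one leaf, whose negative sides are pairwise disjoint.*

*Proof:* If $\beta$ lay in $\alpha^-$, a positively transverse arc from $\beta$ to $\gamma$ would cross $\alpha$, giving $\beta<\alpha$. So $\beta\subset\alpha^+$, and likewise $\alpha\subset\beta^+$. The connected set $\alpha\cup\alpha^-$ therefore misses $\beta$ and lies in $\beta^+$.

Given a family of $k$ leaves as in the statement, choose $g$ with $g\gamma<\alpha_k$. Replacing $\alpha_k$ by $g\alpha$ and $g\beta$ gives a family of $k+1$. ∎

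Let $X_t$ be Brownian motion on $\widetilde M$, with generator the Laplacian and heat kernel $p_t$. We write $\mathbb P_x$ and $\mathbb E_x$ for probability and expectation when $X_0=x$. Two properties of $p_t$ will be used. By positivity and cocompactness, $p_t(x,z)$ has a positive lower bound when $\frac12\le t\le1$ and $d(x,z)$ is bounded. By the parabolic Harnack inequality [LY], there is a constant $A$ such that
$$p_t(x',z)\le A\,p_{t+1}(x,z)\qquad\text{whenever } t\ge1 \text{ and } d(x,x')\le C_0. \tag{1}$$

The first property and Lemma 1 give the following.

> $(*)$ Fix a leaf $\alpha$, a ball $B\subset\alpha^+$, and $R\ge0$. There is $c>0$ such that for every $x$ there is $h\in\Gamma$ with $h\alpha>\lambda(x)$ and $\mathbb P_z(X_t\in hB)\ge c$ whenever $d(z,x)\le R$ and $\frac12\le t\le1$.

Here $hB\subset h\alpha^+\subset\lambda(x)^+$.

## §2. $\mathbf R$-covered implies recurrent

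**Proposition 3.** *If $\mathcal F$ is $\mathbf R$-covered then, from any starting point, Brownian motion almost surely meets every leaf at arbitrarily large times.*

*Proof:* Identify the space of leaves with $\mathbf R$, and put $\ell(t)=\lambda(X_t)$. We show that $\liminf_{t\to\infty}\ell(t)=-\infty$ almost surely. By symmetry the upper limit is then $+\infty$, and the result follows because $\ell$ is continuous.

Choose $X_0$ uniformly in a fundamental domain, and run two independent Brownian motions from it, one for $t\ge0$ and one for $t\le0$. The projection of this path to $M$ is stationary, ergodic, and invariant under reversal of time. Any $\Gamma$-invariant function of the path is a function of its projection. Put
$$b_\pm=\liminf_{t\to\pm\infty}\ell(t)\in[-\infty,\infty].$$
The events $\{b_+<b_-\}$ and $\{b_+>b_-\}$ are invariant under $\Gamma$ and under time shifts, so each has probability 0 or 1. They are disjoint, and time reversal exchanges them. Hence $b_+=b_-$ almost surely.

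Given $X_0$, the variables $b_+$ and $b_-$ are independent. So for almost every $x$, the variable $b_+$ is $\mathbb P_x$-almost surely equal to a constant $b(x)$. The law of $X_1$ has a positive density. The Markov property at time 1 therefore shows that $b(x)$ is almost everywhere equal to a single value $b$, and then that $b_+=b$ almost surely from every starting point. This value is fixed by $\Gamma$. By Lemma 1 no leaf is fixed by $\Gamma$, so $b=\pm\infty$.

Suppose that $b=+\infty$. Then $\ell(t)\to+\infty$ as $t\to\pm\infty$, so there is a first time $T$ at which $\ell$ attains its minimum. This $T$ is a function of the projected path, and shifting the path by $s$ replaces it by $T-s$. By stationarity its law is a translation-invariant probability measure on $\mathbf R$, which is impossible. So $b=-\infty$. ∎

## §3. Branching implies transient

With one-sided branching there need be no drift to carry a path away from a leaf. We argue instead that the path does not have enough time to visit all of the branches.

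**Lemma 4.** *If $\mathcal F$ branches downward, there are a leaf $\alpha$ and a ball $B\subset\alpha^+$ such that Brownian motion started at any point of $B$ stays in $\alpha^+$ forever with probability at least $\frac13$.*

*Proof:* For $0<\epsilon\le1$ and an open set $U$, let
$$G_\epsilon(x,U)=\mathbb E_x\int_0^\infty e^{-\epsilon t}\,\mathbf 1_U(X_t)\,dt .$$
Let $m_\epsilon$ and $M_\epsilon$ be the infimum and supremum of $G_\epsilon(x,\lambda(x)^-)$ over $x\in\widetilde M$. Both are at most $1/\epsilon$. We claim that
$$M_\epsilon\le A'm_\epsilon \tag{2}$$
for a constant $A'$ independent of $\epsilon$.

Given $x$ and $y$, take $g$ as in Lemma 1. Then $g\lambda(y)^-\subset\lambda(x)^-$, so by (1),
$$G_\epsilon(y,\lambda(y)^-)\le G_\epsilon(gy,\lambda(x)^-)\le 1+eA\,G_\epsilon(x,\lambda(x)^-).$$
Thus $M_\epsilon\le1+eA\,m_\epsilon$. The mirror image of $(*)$ gives a positive lower bound for $m_\epsilon$, independent of $\epsilon$. This proves (2).

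Now take $k>2A'$, and leaves $\alpha_1,\dots,\alpha_k<\gamma$ as in Lemma 2. Start the motion at a point $x\in\gamma$, and let $\tau_i$ be the first time it meets $\alpha_i$. It cannot enter $\alpha_i^-$ before then, so the strong Markov property gives
$$G_\epsilon(x,\alpha_i^-)=\mathbb E_x\big[e^{-\epsilon\tau_i}\,G_\epsilon(X_{\tau_i},\alpha_i^-);\ \tau_i<\infty\big]\ \ge\ m_\epsilon\,\mathbb E_x\big[e^{-\epsilon\tau_i}\big].$$
The sets $\alpha_i^-$ are disjoint subsets of $\gamma^-$, so the left sides sum to at most $M_\epsilon$. Divide by $m_\epsilon$, apply (2), and let $\epsilon\to0$. We obtain
$$\sum_{i=1}^k\mathbb P_x(\tau_i<\infty)\le A' .$$
Some $\alpha=\alpha_i$ is therefore met with probability less than $\frac12$. The probability of meeting $\alpha$ is a harmonic, hence continuous, function of the starting point in $\alpha^+$. So it is at most $\frac23$ on a ball about $x$. ∎

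Write $N_R(\lambda)$ for the $R$-neighborhood of $\lambda$ in $\widetilde M$.

**Proposition 5.** *If $\mathcal F$ is not $\mathbf R$-covered then, for each leaf $\lambda$, Brownian motion almost surely meets $\lambda$ only during a bounded set of times. Moreover, for each $R$ there is $C_R$ such that*
$$\int_0^\infty\mathbb P_x\big(X_t\in N_R(\lambda)\big)\,dt\le C_R\qquad\text{for all } x \text{ and } \lambda .$$

*Proof:* We may assume that $\mathcal F$ branches downward. Apply $(*)$ to the leaf and ball of Lemma 4. It gives $c>0$ such that, from any point of $\lambda$, the motion lies in $\lambda^+$ at all times $t\ge1$ with probability at least $c$.

Let $S_1$ be the first time the path meets $\lambda$, and let $S_{j+1}$ be the first such time at or after $S_j+1$. By the strong Markov property, the number $n$ of finite $S_j$ has expectation at most $1/c$. This gives the first assertion.

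The set of $t$ for which the path meets $\lambda$ during $[t,t+1]$ has measure at most $2n$. On the other hand, by $(*)$ and its mirror image, a path started in $N_R(\lambda)$ lies in $\lambda^-$ at time $\frac12$ and in $\lambda^+$ at time 1 with probability at least some $c_R>0$. Such a path meets $\lambda$. Therefore
$$c_R\int_0^\infty\mathbb P_x\big(X_t\in N_R(\lambda)\big)\,dt\le 2\,\mathbb E_x n\le 2/c .\qquad∎$$

Together, Propositions 3 and 5 give:

**Theorem 6.** *For a taut foliation $\mathcal F$ of a closed 3-manifold, with any Riemannian metric, the following are equivalent.*

1. *$\mathcal F$ is $\mathbf R$-covered.*
2. *Brownian motion in $\widetilde M$ almost surely meets every leaf at arbitrarily large times.*
3. *With positive probability, it meets some given leaf at arbitrarily large times.* ∎

## §4. Two-sided branching

In this section $\mathcal F$ branches in both directions. We show that the escape from a leaf is then exponentially fast.

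Let $\rho(\lambda,\mu)$ be the least number of steps in a chain from $\lambda$ to $\mu$ whose consecutive leaves are comparable. This is a $\Gamma$-invariant metric on the set of leaves. A chain can be followed by a path made of transverse arcs and arcs in leaves. If a leaf $\nu$ separates $\lambda$ from $\mu$, this path meets $\nu$, so $\nu$ lies between two consecutive leaves of the chain, or is one of them. Hence
$$\rho(\lambda,\mu)\ge\rho(\lambda,\nu)+\rho(\nu,\mu)-1. \tag{3}$$

Fix a leaf $\lambda$, and put $r(z)=\rho(\lambda,\lambda(z))$. All constants in this section are independent of $\lambda$ and $z$. There is $\delta>0$ such that points at distance at most $\delta$ lie in a common foliation chart. Their leaves are comparable, so
$$|r(z)-r(z')|\le1\quad\text{if } d(z,z')\le\delta. \tag{4}$$

Each set $\{r\le m\}$ is connected, since the path that follows a shortest chain stays inside it. So if $r(z)\ge1$, the set $\{r<r(z)\}$ lies on one side of $\lambda(z)$. We call the other side the *far side* of $\lambda(z)$. If $r(z)=0$, either side may be called the far side. On the far side we have $r\ge r(z)$.

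**Lemma 7.** *Let $D=r(X_0)-\inf_{t\ge0}r(X_t)$. There are $\theta>0$ and $C$ such that $\mathbb E_z\,e^{2\theta D}\le C$ for all $z$.*

*Proof:* Lemma 4 and its mirror image both apply. By $(*)$, with probability bounded below, the path from $z$ is at time 1 in a ball from which it has probability at least $\frac13$ of staying on the far side of $\lambda(z)$ forever. If $R$ is large, the probability of leaving the $R$-ball about $z$ before time 1 is less than half of this lower bound. By (4), there are therefore an integer $K$ and $c>0$ with
$$\mathbb P_z(D\le K)\ge c\quad\text{for all } z.$$

Let $Z$ be the closure of $\{r\le r(z)-K-2\}$. By (4), $r\le r(z)-K-1$ on $Z$, so the path meets $Z$ with probability at most $1-c$. Again by (4), $r\ge r(z)-K-2$ up to and including the first time it does so. The strong Markov property and induction give
$$\mathbb P_z\big(D>j(K+2)\big)\le(1-c)^j .\qquad∎$$

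**Lemma 8.** *There is a constant $C$ such that every $z$ is within distance $C$ of a point $z'$ on the far side of $\lambda(z)$ with $r(z')\ge r(z)+1$.*

*Proof:* Suppose that the far side is the positive side. The other case is the mirror image, and uses upward branching. Fix incomparable leaves $\alpha,\beta$ with a common upper bound, and points $y\in\alpha$, $y'\in\beta$. Choose $h$ with $h\alpha>\lambda(z)$ and $d(z,hy)\le C_0$, and put $z'=hy'$.

By Lemma 2, $h\beta\subset h\alpha^+\subset\lambda(z)^+$. Also $\lambda(z)\subset h\alpha^-$, which is disjoint from $h\beta^-$, so $\lambda(z)$ is not below $h\beta$. Thus $\rho(\lambda(z),h\beta)\ge2$. If $r(z)=0$ we are done, and otherwise (3) gives $r(z')\ge r(z)+1$. ∎

**Proposition 9.** *If $\mathcal F$ has two-sided branching, there are positive constants $C,\theta,\eta$ such that, for all $\lambda$, $z$ and $t$,*
$$\mathbb P_z\big(X_t\in N_1(\lambda)\big)\le C\,e^{-\theta r(z)}\,e^{-\eta t}.$$

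*Proof:* Put $\Delta_T=r(X_T)-r(X_0)$. We first show that $\Delta_T\to\infty$ in probability, uniformly in the starting point. By repeated use of Lemma 8, together with (4), for each $j$ there is a $\delta$-ball at bounded distance from $z$ on which $r\ge r(z)+j$. So $\mathbb P_z(\Delta_1\ge j)\ge c_j>0$.

Given $j$ and $\epsilon>0$, use Lemma 7 to choose $j_0$ with $\mathbb P_z(D>j_0)<\epsilon$ for all $z$. Let $n$ be the first positive integer with
$$r(X_n)-r(X_{n-1})\ge j+2j_0 .$$
If $T$ is large enough, each of the following fails with probability less than $\epsilon$:

- $n\le T$;
- $r(X_t)\ge r(z)-j_0$ for all $t$;
- $r(X_t)\ge r(X_n)-j_0$ for all $t\ge n$.

The last uses the Markov property at the stopping time $n$. When all three hold, $\Delta_T\ge j$. This proves the claim.

Since $\Delta_T\ge-D$, the Cauchy–Schwarz inequality gives
$$\mathbb E_z\,e^{-\theta\Delta_T}\le e^{-\theta j}+\big(\mathbb E_z\,e^{2\theta D}\big)^{1/2}\,\mathbb P_z(\Delta_T<j)^{1/2}.$$
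Choose $j$, and then $T$, so that this is at most $\frac12$ for all $z$. Iterating, and using Lemma 7 for the last incomplete interval of time, we get
$$\mathbb E_z\,e^{-\theta r(X_t)}\le C\,2^{-t/T}e^{-\theta r(z)} .$$
By (4), $r$ is bounded on $N_1(\lambda)$, and Markov's inequality finishes the proof. ∎

## §5. Conical limit sets

Now let $M$ be hyperbolic, so that $\widetilde M=\mathbf H^3$, and fix a point $o$. A point $\xi\in S^2_\infty$ is a *conical limit point* of a leaf $\lambda$ if the geodesic ray from $o$ to $\xi$ comes within a bounded distance of $\lambda$ at arbitrarily large times. The set $\Lambda_c(\lambda)$ of such points does not depend on $o$. For a lift of a compact leaf, it is the conical limit set of the surface group.

The previous sections will give the measure of $\Lambda_c(\lambda)$, and an upper bound for its dimension. We need one lower bound.

**Lemma 10.** *If $\mathcal F$ does not have two-sided branching, then $\Lambda_c(\lambda)$ has Hausdorff dimension 2 for every leaf $\lambda$.*

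*Proof:* We may assume that $\mathcal F$ does not branch upward. The leaves above any given leaf are then totally ordered. By shortening chains, any finite set of leaves has a common upper bound.

Put $a=2\operatorname{diam}M$, and for large $R$ let
$$S=\{s\in\Gamma: R\le d(o,so)\le R+a\}.$$
Then $S=S^{-1}$. Comparison of volumes gives $|S|\ge c_0e^{2R}$. It also gives an angle $\theta_0>0$ such that, for all large $R$, any cone at $o$ of angular radius $\theta_0$ contains at most a quarter of the points $so$. The constants $c_0$ and $\theta_0$ do not depend on $R$.

We first find a compact interval of leaves in which at least half of the steps keep us. Choose leaves $\kappa_0,\kappa_1,\kappa_2$ in turn, so that for all $s\in S\cup\{1\}$,
$$\kappa_0\ge s\lambda(o),\qquad\kappa_1\ge s\kappa_0,\qquad\kappa_2\ge s\kappa_1 .$$
By Lemma 1 we may take $\kappa_0$ to be a translate of $\lambda$. Translation does not change the dimension of $\Lambda_c$, so we assume that $\kappa_0=\lambda$. Let $W=\{\mu:\kappa_0\le\mu\le\kappa_2\}$. All of these leaves meet one compact transverse arc, so they all pass within some distance $R'$ of $o$.

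Let $\mu\in W$ and $s\in S$. Both $\mu$ and $s^{-1}\mu$ are at or above $\lambda(o)$, so they are comparable. If $s^{-1}\mu<\mu$ then $s\mu>\mu$, and conversely. Hence at least half of the $s\in S$ satisfy $s^{-1}\mu\ge\mu$, and at least half satisfy $s^{-1}\mu\le\mu$.

If $\mu\le\kappa_1$, the elements of the first kind give $\mu\le s^{-1}\mu\le\kappa_2$. If $\mu\ge\kappa_1$, those of the second kind give $\kappa_0\le s^{-1}\mu\le\mu$. In either case, $s^{-1}\mu\in W$ for at least half of the $s\in S$.

We now grow a tree of elements $g\in\Gamma$ with $g^{-1}\lambda\in W$, starting from the identity. For each such $g$ we have $d(go,\lambda)\le R'$. The children of $g$ are chosen among the elements $gs$, $s\in S$, with $(gs)^{-1}\lambda\in W$. Discard those for which the segment from $go$ to $gso$ makes an angle less than $\theta_0$ with the segment back to the parent of $g$. At least $|S|/4$ remain.

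There is $b=b(\theta_0)$ such that, for large $R$, a broken geodesic with sides of length at least $R$ and angles at least $\theta_0$ is a quasigeodesic. Its vertices lie within $b$ of the geodesic joining its ends. Among the remaining candidates, keep exactly $n$ whose orbit points are pairwise at least $a+6b+1$ apart. We can do this with $n\ge c_1e^{2R}$, where $c_1>0$ does not depend on $R$.

Each infinite branch of the tree converges to a point of $\Lambda_c(\lambda)$. Suppose that two branches first differ at level $k$, with orbit points $v$ and $v'$. The distances $d(o,v)$ and $d(o,v')$ differ by at most $a+2b$. So at time $d(o,v)\le k(R+a)$, the rays from $o$ to the two limit points are at least 1 apart. The limit points are therefore at visual distance at least $c\,e^{-k(R+a)}$.

Push forward the uniform measure on the branches. A set of diameter less than $c\,e^{-k(R+a)}$ then has measure at most $n^{-k}$. By the mass distribution principle,
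$$\dim\Lambda_c(\lambda)\ge\frac{\log n}{R+a}\ge\frac{2R+\log c_1}{R+a},$$
and this tends to 2 as $R\to\infty$. ∎

**Theorem 11.** *Let $\mathcal F$ be a taut foliation of a closed hyperbolic 3-manifold, and let $\lambda$ be any leaf of $\widetilde{\mathcal F}$.*

1. *$\mathcal F$ is $\mathbf R$-covered if and only if $\Lambda_c(\lambda)$ has full measure.*
2. *$\mathcal F$ has one-sided branching if and only if $\Lambda_c(\lambda)$ has measure zero and Hausdorff dimension 2.*
3. *$\mathcal F$ has two-sided branching if and only if $\Lambda_c(\lambda)$ has Hausdorff dimension less than 2. In this case there is an upper bound $s<2$ for the dimension that holds for all leaves.*

*Proof:* The three conditions on $\mathcal F$ are exhaustive, and the three conditions on $\Lambda_c(\lambda)$ are mutually exclusive. So it suffices to prove the forward implications.

(1) Suppose that the complement of $\Lambda_c(\lambda)$ has positive measure. Then for some $t_0$ so does the set $E$ of points whose rays from $o$ stay at distance at least 2 from $\lambda$ after time $t_0$. Let $u(x)$ be the visual measure of $E$ seen from $x$, normalized so that the sphere has measure 1.

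Take $y\in\lambda$ with $d(o,y)>t_0+1$. If the angle at $y$ between $o$ and $\xi$ is at least $\pi/2$, the ray from $o$ to $\xi$ passes within distance 1 of $y$, so $\xi\notin E$. Hence $u(y)\le\frac12$.

Brownian motion converges to a point $X_\infty\in S^2_\infty$, and $u(x)=\mathbb P_x(X_\infty\in E)$. By martingale convergence, $u(X_t)\to1$ almost surely on the event $\{X_\infty\in E\}$, which has positive probability. This contradicts Proposition 3.

For (2) and (3), let $Y$ be a maximal 1-separated subset of $\lambda$. For $0\le\epsilon<1$ and $d=d(x,z)$, the heat kernel of $\mathbf H^3$ satisfies
$$\int_0^\infty e^{\epsilon t}p_t(x,z)\,dt=\frac{e^{-d\sqrt{1-\epsilon}}}{4\pi\sinh d}\ \ge\ \frac{e^{-sd}}{2\pi},\qquad s=1+\sqrt{1-\epsilon}.$$
The balls of radius $\frac12$ about the points of $Y$ are disjoint and lie in $N_1(\lambda)$. Therefore
$$\sum_{y\in Y}e^{-s\,d(x,y)}\le C\int_0^\infty e^{\epsilon t}\,\mathbb P_x\big(X_t\in N_1(\lambda)\big)\,dt. \tag{5}$$

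Each conical limit point lies, for some integer $R$, in the shadows from $o$ of infinitely many balls $B(y,R)$ with $y\in Y$. Such a shadow has diameter at most $C_Re^{-d(o,y)}$. So whenever the right side of (5) is finite, $\Lambda_c(\lambda)$ has $s$-dimensional Hausdorff measure zero.

(2) By Proposition 5 we may take $\epsilon=0$, so that $s=2$ and $\Lambda_c(\lambda)$ has measure zero. Lemma 10 gives the dimension.

(3) By Proposition 9 we may take any $\epsilon$ with $0<\epsilon<\min(\eta,1)$. This gives $s<2$, independent of $\lambda$. ∎

Calegari's form of Fenley's conjecture asks for a half-space of $\mathbf H^3$ on each side of a leaf. Equivalently, it asks for points on each side from which the leaf has arbitrarily small visual diameter. We obtain this with measure in place of diameter.

**Corollary 12.** *Suppose that $\mathcal F$ has two-sided branching, and let $\epsilon>0$. On each side of every leaf $\lambda$ there is a point from which the geodesic rays that meet $\lambda$ have visual measure less than $\epsilon$.*

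*Proof:* A ray from $x$ that meets $\lambda$ meets some ball $B(y,1)$ with $y\in Y$. The rays meeting this ball have visual measure at most $Ce^{-2d(x,y)}$. By (5) and Proposition 9, these measures sum to at most $Ce^{-\theta r(x)}$. By Lemma 8, $r$ is unbounded on each side of $\lambda$. ∎

The kind of branching is also visible in the coarse position of a single leaf, with no reference to the group.

**Corollary 13.** *Let $\lambda$ and $\lambda'$ be lifted leaves of taut foliations $\mathcal F$ and $\mathcal F'$ of two closed hyperbolic 3-manifolds. Suppose that a quasi-isometry of $\mathbf H^3$ carries $\lambda$ into a bounded neighborhood of $\lambda'$. Then $\mathcal F'$ branches in no more directions than $\mathcal F$ does. In particular, if $\mathcal F$ is $\mathbf R$-covered, so is $\mathcal F'$.*

*Proof:* The boundary map is quasiconformal, and it carries $\Lambda_c(\lambda)$ into $\Lambda_c(\lambda')$. Quasiconformal maps of $S^2$ preserve sets of positive measure, and sets of Hausdorff dimension 2 [GV]. Now apply Theorem 11. ∎

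## §6. Concluding remarks

Theorem 6 gives a probabilistic reading of the examples in [Br]. In those graph manifolds, a Brownian path eventually abandons each lifted leaf of every taut foliation. The same universal cover carries a foliation, invariant under a subgroup of finite index, all of whose leaves the path meets again and again.

What separates Theorem 11 from Fenley's conjecture is the set of limit points that are not conical. A leaf might reach every disk at infinity along long thin fingers which almost all rays miss, and our estimates do not exclude this. With one-sided branching, almost every point of the sphere is in fact a non-conical limit point.

**Question 1.** *If $\mathcal F$ has two-sided branching, do the non-conical limit points of a leaf have measure zero?*

By Theorem 11, a positive answer would prove the conjecture.

For a fibration, the height of a Brownian path behaves like a random walk on the line. The expected time spent near a fixed fiber up to time $T$ therefore grows like $\sqrt T$. Theorem 6 says that the $\mathbf R$-covered foliations are exactly those for which this time is unbounded.

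**Question 2.** *Does it grow like $\sqrt T$ for every $\mathbf R$-covered foliation?*

Finally, our bound in the two-sided case depends on the foliation.

**Question 3.** *Which numbers occur as $\dim\Lambda_c(\lambda)$ for the taut foliations of a fixed hyperbolic 3-manifold? If $\mathcal F$ is minimal, is this dimension the same for all leaves?*
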